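\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\IR}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title{Curvature and area of embedded minimal surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed embedded minimal surface of genus $\gamma$ in a closed
three-manifold of positive Ricci curvature has second fundamental form bounded by
$e^{C(\gamma+1)}$. This makes the compactness theorem of Choi and Schoen effective,
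and the exponential rate is optimal in the round sphere. We also show that the area
is $O(\gamma/\log\gamma)$. Thus the linear area bound obtained from the eigenvalue
estimates of Yang--Yau and Choi--Wang does not have the right order of growth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed orientable Riemannian surface of genus $\gamma$, and let
$\lambda_1(\Sigma)$ be the first positive eigenvalue of its Laplacian. Yang and Yau
\cite{YY} proved that
\begin{equation}\label{eq_YY}
\bar\lambda_1(\Sigma):=\lambda_1(\Sigma)\area(\Sigma)\le 8\pi(\gamma+1).
\end{equation}
The linear growth cannot be improved. As recalled in \cite{MS}, it follows from
\cite{BBD,BM} that the supremum $\Lambda_1(\gamma)$ of $\bar\lambda_1$ over all
metrics satisfies
\begin{equation}\label{eq_lower}
\Lambda_1(\gamma)\ge \tfrac34\pi(\gamma-1)\qquad\text{for large }\gamma.
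\end{equation}

This problem is tied to minimal surfaces in two ways. First, it produces them:
maximizing metrics are induced by branched minimal immersions into spheres
\cite{Nad,EI}. Matthiesen and Siffert \cite{MS} proposed to obtain maximizers in
every genus by attaching thin handles. Their argument is reported in \cite{KPS} to
contain gaps, and existence was established in \cite{Pet,KPS}. An equivariant
version of the problem yields many \emph{embedded} minimal surfaces in $\Sph^3$
\cite{KKMS}.

Second, it controls them. Choi and Wang \cite{CW} showed that $\lambda_1\ge1$ for
every closed embedded minimal surface in $\Sph^3$, with a similar bound in ambient
manifolds of positive Ricci curvature. By \eqref{eq_YY}, the area is then at most
linear in the genus. Choi and Schoen \cite{CS} deduced that the embedded minimal
surfaces of fixed genus form a smoothly compact set. Their proof is by
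contradiction and does not say how the curvature bound depends on the genus. This
leaves two questions. How small can the handles of an embedded minimal surface of
genus $\gamma$ be? And can its area grow linearly, as $\Lambda_1(\gamma)$ does? We
answer both.

In the following statements $(M,g)$ is a closed Riemannian three-manifold with
$\Ric>0$, and $\Sigma\subset M$ is a closed, connected, embedded minimal surface
with second fundamental form $A$. It may be one-sided or non-orientable. We put
$\gamma=1-\chi(\Sigma)/2$, which is the genus if $\Sigma$ is orientable.

\begin{theorem}\label{thm_main}
There is a constant $C=C(M,g)$ such that
\[
\max_\Sigma|A|\le e^{C(\gamma+1)}.
\]
Moreover, for every $x\in\Sigma$, the part of $\Sigma$ in the ball of $M$ with
center $x$ and radius $e^{-C(\gamma+1)}$ is contained in a single graph over
$T_x\Sigma$ of slope at most $1/10$.
\end{theorem}

The exponential rate is optimal. For all large $m$, Kapouleas and Yang \cite{KY}
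constructed an embedded minimal surface of genus $m^2+1$ in $\Sph^3$. It consists
of two copies of the Clifford torus joined by catenoidal necks of radius comparable
to $m^{-1}e^{-m^2/4\pi}$. Hence $\max|A|\ge e^{\gamma/4\pi}$ for these surfaces
when $m$ is large.

\begin{theorem}\label{thm_area}
There is a constant $C=C(M,g)$ such that
\[
\area(\Sigma)\le C\,\frac{\gamma+1}{\log(\gamma+2)}.
\]
\end{theorem}

Neither proof uses an eigenvalue estimate. In the round sphere the two theorems
give new information on the first eigenvalue in return.

\begin{cor}\label{cor_eigen}
There is an absolute constant $C$ such that every closed embedded minimal surface
$\Sigma\subset\Sph^3$ of genus $\gamma\ge2$ satisfies
\[
\lambda_1(\Sigma)\ge 1+e^{-C\gamma}
\qquad\text{and}\qquad
\bar\lambda_1(\Sigma)\le C\frac{\gamma}{\log\gamma}.
\]
In particular, for large $\gamma$ no metric attaining $\Lambda_1(\gamma)$ is
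induced by a minimal embedding into $\Sph^3$.
\end{cor}

\begin{proof}
Duncan, Sire and Spruck \cite{DSS} proved that
$\lambda_1(\Sigma)\ge1+a/(b+\max|A|^6)$ with absolute constants $a,b>0$. So the
first inequality follows from Theorem~\ref{thm_main}. The coordinate functions are
eigenfunctions with eigenvalue $2$, so $\lambda_1\le2$, and the second inequality
follows from Theorem~\ref{thm_area}. The last assertion follows by comparison with
\eqref{eq_lower}.
\end{proof}

As far as we know, neither an explicit curvature bound in terms of the genus nor a
sublinear area bound was available before, even in $\Sph^3$. The closest earlier
work we know of, besides \cite{CW,CS}, bounds area or topology in terms of the
Morse index; see Chodosh--Ketover--Maximo \cite{CKM} and Song \cite{Song}.

Several of our tools are borrowed. Splitting a minimal surface into a sheeted and a
non-sheeted part, and counting the scales at which something happens, are ideas
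from \cite{Song}. The distance between disjoint minimal surfaces has been used as a
supersolution since Frankel \cite{Fra}; see also Ilmanen \cite{Ilm}. Estimates for
the logarithm of the separation of two sheets are central to the work of Colding
and Minicozzi \cite{CM}. The new point is that these tools combine to a bound,
linear in the genus, for the Dirichlet energy of the logarithm of a single scale
function on $\Sigma$. Trudinger's argument \cite{Tru} turns this into a pointwise
bound of the correct order.

We should say plainly what is left open. We do not expect Theorem~\ref{thm_area} to
be sharp. The examples in $\Sph^3$ known to us have area $O(\sqrt\gamma)$, and we
have not been able to prove a bound $O(\gamma^{1-\eps})$. We do not find the best
constant in the exponent of Theorem~\ref{thm_main}. Finally,
Corollary~\ref{cor_eigen} is far from Yau's conjecture that $\lambda_1=2$, and we
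compute no new value of $\Lambda_1$.

\smallskip
\textbf{Outline.}
In Section~\ref{sec_scale} we define the scale function $h$, state the main
technical result and explain the ideas behind it. Section~\ref{sec_area} contains
two area estimates. In Section~\ref{sec_ineq} we derive a differential inequality
for the distance between neighbouring sheets. In Section~\ref{sec_nonsheet} we
estimate the region where there is no nearby sheet. The technical result is proved
in Section~\ref{sec_tech}, and the two theorems in Section~\ref{sec_proofs}.

\section{The scale function and main ideas of the proof}\label{sec_scale}

\subsection{Conventions}

After rescaling, we assume that $M$ has $|\sec|\le1$, injectivity radius at least
$10$, and $\Ric\ge\beta>0$. Constants $C,c>0$ depend only on $(M,g)$. We write $d$
and $B_r(x)$ for the intrinsic distance and open balls of $\Sigma$, and $\dist$ and
$B^M_r(x)$ for those of $M$. We use $\Delta=\operatorname{div}\nabla$ on $\Sigma$.
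Put
\[
G=\int_\Sigma(1+|A|^2).
\]
The Gauss curvature of $\Sigma$ is $K=\sec(T\Sigma)-|A|^2/2$. Hence
$-K\le1+|A|^2$, and the Gauss--Bonnet theorem gives
\begin{equation}\label{eq_GB}
G\le3\area(\Sigma)+8\pi\gamma.
\end{equation}

We use the following standard consequence of the interior estimates for the minimal
surface equation; see \cite[Chapter 2]{CM}. Graphs are taken in normal coordinates
of $M$ centered at $x$.

\begin{lemma}\label{lem_local}
There is $\eps_0=\eps_0(M,g)\in(0,1/10)$ such that the following holds whenever
$0<r\le1$ and $|A|\le6/r$ on $B_{r/2}(x)$.
\begin{enumerate}
\item[(i)] $B_{\eps_0r}(x)$ is a graph over a domain in $T_x\Sigma$ of slope at
most $1/10$, and $\dist(x,y)\ge d(x,y)/2$ if $d(x,y)\le\eps_0r$.
\item[(ii)] $s^2\le\area B_s(x)\le4s^2$ for $s\le\eps_0r$.
\item[(iii)] $|\nabla A|\le Cr^{-2}$ on $B_{\eps_0r}(x)$.
\end{enumerate}
\end{lemma}

It implies the small total curvature estimate of \cite{CS} for intrinsic balls:
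\begin{equation}\label{eq_epsreg}
|A|(x)\ge1/r,\quad r\le1\qquad\Longrightarrow\qquad\int_{B_r(x)}|A|^2\ge c.
\end{equation}
Indeed, let $y$ maximize $(r-d(x,\cdot))|A|$ on $\overline{B_r(x)}$ and put
$s=1/|A|(y)$. Then $s\le r-d(x,y)$, and $|A|\le2/s$ on $B_{s/2}(y)\subset B_r(x)$.
By (iii), $|A|\ge1/(2s)$ on a ball $B_{cs}(y)$, and (ii) gives \eqref{eq_epsreg}.

\subsection{The curvature scale}

We select points $p_1,p_2,\dots$ of $\Sigma$ inductively. Call $y$ eligible at step
$j$ if $|A|(y)\ge1$ and $d(y,p_i)\ge2/|A|(y)$ for all $i<j$. The eligible points
form a compact set. If it is empty, we stop. Otherwise we let $p_j$ maximize $|A|$
on it and put $r_j=1/|A|(p_j)$.

Then $r_1\le r_2\le\dots$, and so the balls $B_{r_j}(p_j)$ are disjoint. By
\eqref{eq_epsreg} the process stops, and the set $S$ of selected points satisfies
\begin{equation}\label{eq_count}
\#S\le CG.
\end{equation}
Define the $1$-Lipschitz function
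\[
\rho(x)=\min\Big\{1,\ \min_j\big(d(x,p_j)+r_j\big)\Big\}.
\]
We claim that
\begin{equation}\label{eq_Arho}
|A|\le3/\rho\qquad\text{on }\Sigma.
\end{equation}
This is clear where $|A|<1$. If $|A|(y)\ge1$, let $j$ be the first index with
$d(y,p_j)<2/|A|(y)$. It exists because the process has stopped. The point $y$ was
eligible at step $j$, so $r_j\le1/|A|(y)$, and \eqref{eq_Arho} follows.
Consequently Lemma~\ref{lem_local} applies at every $x$ with $r=\rho(x)$.

\subsection{The distance to the next sheet}

Let
\[
\delta(x)=\min\big\{\dist(x,y):\ y\in\Sigma,\ d(x,y)\ge\eps_0\rho(x)/2\big\},
\]
with $\min\emptyset=\infty$. This function is lower semicontinuous, and it is
positive because $\Sigma$ is embedded. We define the \emph{sheeted region} and the
\emph{scale function} by
\[
\mathcal S=\{\delta<\eps_0\rho/4\},\qquad h=\min\{\delta,\eps_0\rho/8\}.
\]

\begin{lemma}\label{lem_h}
\begin{enumerate}
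\item[(i)] The set $\mathcal S$ is open. Near each of its points, $\delta$ equals
$\dist(\cdot,\Sigma')$ for a fixed closed set $\Sigma'\subset\Sigma$, and this
distance is attained in the interior of $\Sigma'$ relative to $\Sigma$.
\item[(ii)] The function $h$ is $1$-Lipschitz.
\item[(iii)] If $r\le h(x)$, then $\Sigma\cap B^M_r(x)\subset B_{2r}(x)$. This set
is contained in a graph over $T_x\Sigma$ of slope at most $1/10$, and its area is
at most $16r^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem_local}(i), the points $y$ with
$\eps_0\rho(x)/2\le d(x,y)\le\eps_0\rho(x)$ satisfy
$\dist(x,y)\ge\eps_0\rho(x)/4$. So for $x\in\mathcal S$, every minimizer in the
definition of $\delta(x)$ has $d(x,y)>\eps_0\rho(x)$.

Fix $x_0\in\mathcal S$ and let
$\Sigma'=\{y:d(x_0,y)\ge\frac34\eps_0\rho(x_0)\}$. For $x$ near $x_0$,
\[
\{d(x,\cdot)>\eps_0\rho(x)\}\subset\operatorname{int}\Sigma'
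\subset\Sigma'\subset\{d(x,\cdot)\ge\eps_0\rho(x)/2\}.
\]
The minimizers for $x_0$ lie in $\Sigma'$. Thus
$\delta(x)\le\dist(x,\Sigma')<\eps_0\rho(x)/4$ for $x$ near $x_0$. Hence
$x\in\mathcal S$, and the minimizers for $x$ lie in
$\operatorname{int}\Sigma'$. This proves (i).

By (i), $h$ is locally $1$-Lipschitz on $\mathcal S$. On the open set
$\{\delta>\eps_0\rho/8\}$ it equals $\eps_0\rho/8$. These two sets cover $\Sigma$,
which gives (ii).

If $y\in\Sigma$ and $\dist(x,y)<r\le h(x)$, then $d(x,y)<\eps_0\rho(x)/2$ by the
definition of $\delta$. Hence $d(x,y)<2r\le\eps_0\rho(x)/4$, and (iii) follows from
Lemma~\ref{lem_local}.
\end{proof}

\subsection{The main technical result}

\begin{theorem}\label{thm_tech}
The scale function satisfies
\begin{equation}\label{eq_energy}
\int_\Sigma|\nabla\log h|^2\le CG.
\end{equation}
Moreover, for $0<r\le1/2$,
\begin{equation}\label{eq_small}
\area\{h<r\}\le\frac{CG}{\log(1/r)}
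\end{equation}
and
\begin{equation}\label{eq_large}
\area\{h\ge r\}\le\frac Cr.
\end{equation}
\end{theorem}

\subsection{Some ideas in the proof}

The model case is a pair of sheets joined by $\gamma$ necks of radius $\tau$. The
separation of the sheets is approximately a positive Jacobi field. Since $\Ric>0$,
the necks must be able to destabilize the sheets. A neck has capacity about
$1/\log(1/\tau)$, so we expect $\log(1/\tau)\lesssim\gamma$. The inequality
\eqref{eq_small} is a general form of this computation. It restricts $h$ on most of
the surface, but it does not exclude one neck that is much smaller than all the
others.

For that we need \eqref{eq_energy}. The analogous estimate for $\rho$ is false:
around a neck, $\rho$ is comparable to the distance $s$ from the neck, and each
dyadic annulus contributes a fixed amount to the energy of $\log\rho$. But in these
annuli the surface is sheeted, with $h\approx\tau\log(s/\tau)$, and the energy of
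$\log h$ is summable. In general, the energy of $\log h$ on the sheeted region is
controlled by the non-sheeted region. We show that the latter occupies only $O(G)$
balls, counted over all scales together.

\section{Two area estimates}\label{sec_area}

The first estimate goes back to Fiala \cite{Fia}.

\begin{lemma}\label{lem_rho}
For $0<r\le1$ we have $\area\{\rho<r\}\le CGr^2$. Consequently, for $0<a<b\le1$,
\[
\int_{\{a<\rho<b\}}\rho^{-2}\le CG\big(1+\log(b/a)\big).
\]
\end{lemma}

\begin{proof}
The set $\{\rho<r\}$ lies in the intrinsic $r$-neighbourhood of $S$. Consider a
unit speed geodesic of $\Sigma$ starting at a point of $S$. Let $T\le r$ be maximal
such that it realizes the distance to $S$ on $[0,T]$. These segments cover the
neighbourhood, and almost every point lies on only one of them.

The polar area element $J\ge0$ along such a segment satisfies $J(0)=0$, $J'(0)=1$
and $J''=-KJ\le(1+|A|^2)J$. Therefore
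\[
\int_0^TJ\,dt\le\frac{r^2}2\Big(1+\int_0^T(1+|A|^2)J\,dt\Big).
\]
Integrating over the directions and summing over $S$ gives
$\area\{\rho<r\}\le\frac{r^2}2(2\pi\#S+G)$. Now use \eqref{eq_count}. The second
assertion follows by a dyadic decomposition.
\end{proof}

\begin{lemma}\label{lem_pack}
Let $0<r\le1$, $\Theta\ge1$ and $p\in M$. Then $\area\{h\ge r\}\le C/r$ and
\[
\area\big(\{h\ge r\}\cap B^M_{\Theta r}(p)\big)\le C\Theta^3r^2.
\]
\end{lemma}

\begin{proof}
In either set, choose a maximal subset whose points are at distance at least $r$
from each other in $M$. By volume comparison it has at most $Cr^{-3}$ points in the
first case and at most $C\Theta^3$ in the second. The balls of $M$ of radius $r$
around these points cover the set. Apply Lemma~\ref{lem_h}(iii) to each of them.
\end{proof}

\section{A differential inequality for the distance between sheets}\label{sec_ineq}

The neighbouring sheet may contain arbitrarily small necks, and it need not be
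nearly parallel to the given one. The next estimate uses only that it is minimal.

\begin{prop}\label{prop_ineq}
In the sense of distributions on $\mathcal S$,
\begin{equation}\label{eq_super}
\Delta\log\delta\le-\beta-\tfrac14|\nabla\log\delta|^2.
\end{equation}
Hence every Lipschitz function $\phi$ with compact support in $\mathcal S$
satisfies
\begin{equation}\label{eq_weak}
\int_\Sigma\phi^2\Big(\beta+\tfrac14|\nabla\log\delta|^2\Big)
\le2\int_\Sigma\phi\,\langle\nabla\phi,\nabla\log\delta\rangle.
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{lem_h}(i), $\delta$ is locally the minimum of a family of smooth
functions with uniformly bounded second derivatives. So $\log\delta$ is locally
semiconcave. It is twice differentiable almost everywhere, and the singular part of
its Laplacian is non-positive. It therefore suffices to find, at each
$x\in\mathcal S$, a smooth function $\tilde\delta$ that touches $\delta$ from above
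at $x$ and satisfies \eqref{eq_super} there.

Let $t=\delta(x)<1/4$, and let $y\in\operatorname{int}\Sigma'$ be a nearest point.
The minimizing geodesic $\omega\colon[0,t]\to M$ from $x$ to $y$ meets $\Sigma$
orthogonally at $y$. Put $n=\omega'(0)$. Choose orthonormal bases $e_1,e_2$ of
$T_x\Sigma$ and $f_1,f_2$ of $n^\perp$ such that
\[
e_1=f_1,\qquad e_2=qf_2+\sigma n,\qquad 0\le q\le1,\qquad q^2+\sigma^2=1.
\]
Extend $f_1,f_2$ by parallel transport along $\omega$. Then $f_1(t),f_2(t)$ is an
orthonormal basis of $T_y\Sigma$. With $\theta=(1+q)/2$, define
\[
\tilde\delta\big(\exp^\Sigma_x(u_1e_1+u_2e_2)\big)
=\dist\Big(\exp^\Sigma_x(u_1e_1+u_2e_2),\
\exp^\Sigma_y\big(\theta u_1f_1(t)+\theta u_2f_2(t)\big)\Big).
\]
This function is smooth near $x$ and touches $\delta$ from above at $x$. The first
variation formula gives $|\nabla\tilde\delta|^2(x)=\sigma^2$.

We apply the second variation formula in the directions $e_1$ and $e_2$ and add the
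results. The boundary terms are multiples of the mean curvature vectors of $\Sigma$
at $x$ and at $y$, so they vanish. Let $a_1,a_2$ be the affine functions on $[0,t]$
with
\[
a_1(0)=1,\qquad a_2(0)=q,\qquad a_1(t)=a_2(t)=\theta.
\]
The fields $a_if_i$ have the same boundary values as the components normal to
$\omega$ of the two variation fields. By the index lemma,
\[
\Delta\tilde\delta(x)\le\sum_{i=1}^2\int_0^t
\big((a_i')^2-a_i^2\sec(f_i,\omega')\big)\,ds.
\]
The derivative terms contribute $(1-q)^2/(2t)\le\sigma^2/(2t)$. Since
$q\le a_i\le1$, we have $0\le1-a_i^2\le\sigma^2$. So the curvature terms contribute
at most $-\beta t+2\sigma^2t$. Hence, at $x$,
\[
\Delta\log\tilde\delta\le-\beta+2\sigma^2+\frac{\sigma^2}{2t^2}-\frac{\sigma^2}{t^2}
\le-\beta-\frac{\sigma^2}{4t^2},
\]
where we used $t<1/4$. This is \eqref{eq_super}. Testing it with $\phi^2$ gives
\eqref{eq_weak}.
\end{proof}

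\section{The non-sheeted region}\label{sec_nonsheet}

Let $\mathcal N=\{h\ge\eps_0\rho/25\}$. This section is devoted to the following
estimate. In contrast to Lemma~\ref{lem_rho}, it has no logarithmic factor.

\begin{prop}\label{prop_nonsheet}
$\displaystyle\int_{\mathcal N}\rho^{-2}\le CG$.
\end{prop}

\subsection{Active and isolated pairs}

In this section $r$ ranges over the numbers $2^{-k}$, $k\ge0$. Choose nested sets
\[
S_1\subset S_{1/2}\subset S_{1/4}\subset\dots\subset S
\]
such that $S_r$ is a maximal subset of $S$ whose points are at distance at least
$r$ from each other in $M$. For $z\in S$, let $t(z)$ be the largest $r$ with
$z\in S_r$. A \emph{pair} is an element $(z,r)$ with $z\in S_r$.

We call a pair $(z,r)$ \emph{active} if there are $x\in\mathcal N$ and $p_j\in S$
with
\begin{equation}\label{eq_active}
r/2<\rho(x)=d(x,p_j)+r_j\le r\qquad\text{and}\qquad\dist(z,p_j)<r.
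\end{equation}
Every $x\in\mathcal N$ with $\rho(x)<1$ occurs in this way for some pair. The
points $x$ that occur for $(z,r)$ lie in $B^M_{2r}(z)$ and satisfy
$h(x)\ge\eps_0r/50$. By Lemma~\ref{lem_pack}, they contribute at most $C$ to the
integral in Proposition~\ref{prop_nonsheet}. So we have to count active pairs.

Let $\Lambda\ge16$ be a power of $4$. We call a pair $(z,r)$ with
$r\le\Lambda^{-2}$ \emph{$\Lambda$-isolated} if
\[
\dist(z,p_j)+r_j\notin(r/\Lambda,\Lambda r)\qquad\text{for all }j.
\]
Constants $C_\Lambda$ may depend on $\Lambda$ as well as on $(M,g)$.

\begin{lemma}\label{lem_nonisolated}
At most $C_\Lambda\#S$ pairs with $r\le\Lambda^{-2}$ fail to be $\Lambda$-isolated.
\end{lemma}

\begin{proof}
Let $(z,r)$ be such a pair, with $r/\Lambda<\dist(z,p_j)+r_j<\Lambda r$. We assign
it to a point of $S$ as follows.

If $r_j>r/(2\Lambda)$, we assign it to $p_j$. In this case $r$ is within a factor
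$2\Lambda$ of $r_j$.

Otherwise $\dist(z,p_j)>r/(2\Lambda)$. Choose $z'\in S_{r/(4\Lambda)}$ with
$\dist(z',p_j)<r/(4\Lambda)$. Then $0<\dist(z,z')<2\Lambda r$, so $z$ and $z'$ do
not both belong to $S_{2\Lambda r}$. Thus one of them, say $z^*$, satisfies
$r/(4\Lambda)\le t(z^*)\le\Lambda r$. We assign the pair to $z^*$.

A given point of $S$ thus receives pairs with at most $C_\Lambda$ values of $r$.
For each value, the centers $z$ are $r$-separated and lie within distance
$2\Lambda r$ of that point. Hence it receives at most $C_\Lambda$ pairs.
\end{proof}

Suppose now that $(z,r)$ is active and $\Lambda$-isolated. The point $p_j$ in
\eqref{eq_active} has $\dist(z,p_j)+r_j<2r$, and therefore
\begin{equation}\label{eq_deep}
\dist(z,p_j)+r_j\le r/\Lambda.
\end{equation}
If $y\in\Sigma$ and $s=\dist(z,y)$ lies in $[2r/\Lambda,\Lambda r/2]$, then
$\dist(y,p_i)+r_i\ge s/2$ for every $i$. So \eqref{eq_Arho} gives
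\begin{equation}\label{eq_decay}
|A|(y)\le6/\dist(z,y)\qquad\text{if }\ 2r/\Lambda\le\dist(z,y)\le\Lambda r/2.
\end{equation}
We associate with the pair the annulus
\[
\mathcal A(z,r)=\big\{y\in\Sigma:\ r/\sqrt\Lambda\le\dist(z,y)\le\sqrt\Lambda\,r\big\}.
\]

\begin{lemma}\label{lem_overlap}
A point of $\Sigma$ lies in $\mathcal A(z,r)$ for at most $C_\Lambda$ active
$\Lambda$-isolated pairs $(z,r)$.
\end{lemma}

\begin{proof}
Suppose that $y$ lies in the annuli of two such pairs $(z,r)$ and $(z',r')$ with
$r'\le r/(4\Lambda)$. Applying \eqref{eq_deep} to $(z',r')$, we find $p_j$ with
\[
\dist(y,p_j)+r_j\le2\sqrt\Lambda\,r'\le\frac r{2\sqrt\Lambda}.
\]
Then $\dist(z,p_j)+r_j$ lies between $r/(2\sqrt\Lambda)$ and $2\sqrt\Lambda\,r$.
This is impossible, since $(z,r)$ is $\Lambda$-isolated. So only $C_\Lambda$ values
of $r$ occur. For each of them, the centers are $r$-separated and lie within
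distance $\sqrt\Lambda\,r$ of $y$.
\end{proof}

\subsection{Isolated active pairs carry curvature}

The next lemma is proved by contradiction, but the constant it produces does not
depend on the genus or the area of $\Sigma$.

\begin{lemma}\label{lem_carry}
There is $\Lambda=\Lambda(M,g)$ such that every active $\Lambda$-isolated pair
satisfies
\[
\int_{\mathcal A(z,r)}|A|^2\ge1/\Lambda.
\]
\end{lemma}

\begin{proof}
Otherwise there are surfaces $\Sigma_n$ with counterexamples $(z_n,r^{(n)})$ for
$\Lambda_n=4^n$. Rescale $M$ by $1/r^{(n)}\ge\Lambda_n^2$ and use normal
coordinates centered at $z_n$. The ambient metrics converge to the Euclidean
metric, smoothly on compact sets. We pass to subsequences freely.

\smallskip
\textsc{Step 1:} \emph{Limit planes.}
By \eqref{eq_decay}, the curvature of $\Sigma_n$ is locally bounded in
$\IR^3\setminus\{0\}$, and by assumption it tends to zero locally in $L^2$.
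Lemma~\ref{lem_local}(ii),(iii) then shows that $|A|\to0$ locally uniformly in
$\IR^3\setminus\{0\}$.

Suppose that $y_n\in\Sigma_n$ converge to $y\ne0$ and that the tangent planes at
$y_n$ converge to an affine plane $\Pi'$. We call $\Pi'$ a limit plane. Along any
compact path in $\Pi'\setminus\{0\}$ starting at $y$, the surface $\Sigma_n$ can be
continued uniquely from $y_n$ as a graph over $\Pi'$, and these graphs tend to zero
in $C^1$. Two transversal limit planes would meet at a point other than the origin
and force $\Sigma_n$ to intersect itself. Hence all limit planes are parallel.

\smallskip
\textsc{Step 2:} \emph{A limit plane through the origin.}
Let $x_n$ and $q_n$ be the points called $x$ and $p_j$ in \eqref{eq_active}. By
\eqref{eq_active} and \eqref{eq_deep}, in the rescaled metric,
\[
q_n\to0,\qquad|A|(q_n)\to\infty,\qquad
\tfrac12-o(1)\le d(x_n,q_n)\le1,\qquad h(x_n)\ge c_0:=\eps_0/50.
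\]
By Lemma~\ref{lem_h}(iii), the part of $\Sigma_n$ in $B^M_{c_0}(x_n)$ lies in the
intrinsic ball $B_{2c_0}(x_n)$, and in a single graph of small slope. In
particular, it does not contain $q_n$. So $x_n\to x\ne0$.

Let $\Pi$ be the limit plane through $x$. A minimizing geodesic of $\Sigma_n$ from
$x_n$ to $q_n$ has length at most $1$, and its geodesic curvature in $M$ tends to
zero away from the origin. Its initial part thus converges to a straight segment in
$\Pi$ from $x$ to $0$. Hence $0\in\Pi$.

\smallskip
\textsc{Step 3:} \emph{Multiplicity one.}
Let $D$ be the ball of radius $t=c_0/4$ around the origin. Consider any points
$y_n\in\Sigma_n\cap\partial D$. Their limit plane $\Pi'$ is parallel to $\Pi$ and
at distance at most $t$ from it. Continue $\Sigma_n$ from $y_n$ along a path in
$\Pi'\setminus\{0\}$ to the point above $x$. We arrive in $B^M_{c_0}(x_n)$, hence
on the single graph through $x_n$. It follows that $\Pi'=\Pi$.

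Moreover, two distinct points of $\Sigma_n$ near $\partial D$ cannot have the same
projection to $\Pi$ for large $n$. Indeed, continuing both along the same path
would give two distinct points of that graph above $x$. Conversely, continuation
from $x_n$ gives a point of $\Sigma_n$ above every point of $\Pi$ near
$\partial D$. Thus $\Sigma_n\cap\partial D$ is a single closed curve, which
converges in $C^1$ to the circle $\Pi\cap\partial D$.

The first variation formula for the position vector field now gives
\[
(2+o(1))\area(\Sigma_n\cap D)\le t\cdot\operatorname{length}(\Sigma_n\cap\partial D)
=2\pi t^2+o(1).
\]
So the density ratio of $\Sigma_n$ in the ball of radius $t-o(1)$ around $q_n$ is
at most $1+o(1)$. By Allard's regularity theorem \cite{All} and interior estimates,
$|A|(q_n)$ is bounded. This contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_nonsheet}]
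Fix $\Lambda$ as in Lemma~\ref{lem_carry}. The region $\{\rho>\Lambda^{-2}\}$
contributes at most $\Lambda^4\area(\Sigma)\le CG$. The rest of $\mathcal N$
contributes at most $C$ times the number of active pairs with $r\le\Lambda^{-2}$.
At most $CG$ of these fail to be $\Lambda$-isolated, by
Lemma~\ref{lem_nonisolated} and \eqref{eq_count}. The number of the others is at
most $C\int_\Sigma|A|^2\le CG$, by Lemmas~\ref{lem_overlap} and \ref{lem_carry}.
\end{proof}

\section{Proof of the main technical theorem}\label{sec_tech}

The estimate \eqref{eq_large} is part of Lemma~\ref{lem_pack}. The other two follow
from \eqref{eq_weak} with different test functions.

\begin{proof}[Proof of \eqref{eq_energy}]
Let
\[
\phi=\min\Big\{1,\ \log\frac{\eps_0\rho}{8h}\Big\}\ge0.
\]
This function is Lipschitz. Its support lies in the compact subset
$\{\delta\le\eps_0\rho/8\}$ of $\mathcal S$, and $h=\delta$ where $\phi>0$. Since
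$8e<25$, we have $\phi=1$ on the open set $\Sigma\setminus\mathcal N$. On
$\mathcal N$, both $|\nabla\log h|$ and $|\nabla\phi|$ are at most $C/\rho$,
because $h$ and $\rho$ are $1$-Lipschitz. Hence \eqref{eq_weak} gives
\[
\frac14\int_{\Sigma\setminus\mathcal N}|\nabla\log h|^2
\le C\int_{\mathcal N}\rho^{-2}.
\]
The integral of $|\nabla\log h|^2$ over $\mathcal N$ obeys the same bound. Now
apply Proposition~\ref{prop_nonsheet}.
\end{proof}

\begin{proof}[Proof of \eqref{eq_small}]
Since $\area(\Sigma)\le G$, we may assume that $r$ is small. Put $a=16r/\eps_0$ and
$b=\sqrt r$, so that $\log(b/a)\ge\frac14\log(1/r)\ge1$. Let $\eta$ be $0$ on
$\{\rho\le a\}$, $1$ on $\{\rho\ge b\}$, and $\log(\rho/a)/\log(b/a)$ in between.
By Lemma~\ref{lem_rho},
\[
\int_\Sigma|\nabla\eta|^2\le\frac1{\log^2(b/a)}\int_{\{a<\rho<b\}}\rho^{-2}
\le\frac{CG}{\log(1/r)}.
\]

Let $\psi$ be a non-increasing smooth function that equals $1$ on $[0,r]$ and $0$
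on $[2r,\infty)$, and put $\phi=\eta\,\psi(h)$. Where $\phi\ne0$ we have
$h<2r<\eps_0\rho/8$, and so $h=\delta$. Thus $\phi$ is admissible in
\eqref{eq_weak}. The term in which the derivative falls on $\psi$ is non-positive.
Therefore
\[
\int_\Sigma\phi^2\Big(\beta+\tfrac14|\nabla\log\delta|^2\Big)
\le2\int_\Sigma\phi\,|\nabla\eta|\,|\nabla\log\delta|
\le\frac14\int_\Sigma\phi^2|\nabla\log\delta|^2+4\int_\Sigma|\nabla\eta|^2.
\]
Since $\phi=1$ on $\{h<r\}\cap\{\rho\ge b\}$, we conclude that
\[
\area\{h<r\}\le\frac4\beta\int_\Sigma|\nabla\eta|^2+\area\{\rho<b\}
\le\frac{CG}{\log(1/r)}+CGr,
\]
where we used Lemma~\ref{lem_rho} again. This proves \eqref{eq_small}.
\end{proof}

\section{Proofs of the main results}\label{sec_proofs}

\begin{proof}[Proof of Theorem~\ref{thm_area}]
Adding \eqref{eq_small} and \eqref{eq_large} and using \eqref{eq_GB}, we obtain
\[
\area(\Sigma)\le\frac Cr+\frac{C(\area(\Sigma)+\gamma)}{\log(1/r)}
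\qquad\text{for }0<r\le1/2.
\]
Take $r=c_1/\sqrt{\gamma+1}$, with $c_1=c_1(M,g)$ so small that the area term on
the right can be absorbed. Then
\[
\area(\Sigma)\le C\sqrt{\gamma+1}+\frac{C\gamma}{\log(\gamma+2)}
\le C\frac{\gamma+1}{\log(\gamma+2)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By Theorem~\ref{thm_area} and \eqref{eq_GB}, we have $G\le C(\gamma+1)$. Put
\[
u=\log(1/h),\qquad L=\max_\Sigma u>0,\qquad m(t)=\area\{u>t\}.
\]
We have $|A|\le1/h$ by \eqref{eq_Arho}. In view of Lemma~\ref{lem_h}(iii), it
therefore suffices to show that $L\le C(\gamma+1)$.

\smallskip
\textsc{Step 1:} \emph{A Sobolev inequality.}
Embed $M$ isometrically into a Euclidean space. There the mean curvature of
$\Sigma$ is bounded in terms of the embedding. So the Michael--Simon inequality
\cite{MiSi} gives $C_1=C_1(M,g)$ with
\[
\|f\|_{L^2(\Sigma)}\le C_1\int_\Sigma(|\nabla f|+|f|)
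\]
for all Lipschitz functions $f$. Put $a_0=(2C_1)^{-2}$. Taking $f=1$ shows that
$\area(\Sigma)>a_0$. By H\"older's inequality,
\begin{equation}\label{eq_sob}
\|f\|_{L^2(\Sigma)}\le2C_1\int_\Sigma|\nabla f|
\qquad\text{if }\area\{f\ne0\}\le a_0.
\end{equation}

\smallskip
\textsc{Step 2:} \emph{Iteration over level sets.}
For $j\ge0$ let $t_j=\inf\{t:m(t)\le4^{-j}a_0\}$. This is a non-decreasing sequence
of real numbers with
\[
\area\{u>t_j\}\le4^{-j}a_0\le\area\{u\ge t_j\}.
\]
By \eqref{eq_small}, we have $t_0\le C(\gamma+1)$. Apply \eqref{eq_sob} to
$f=\min\{(u-t_j)_+,\,t_{j+1}-t_j\}$. With
$E_j=\int_{\{t_j<u<t_{j+1}\}}|\nabla u|^2$, we get
\[
(t_{j+1}-t_j)\,2^{-j-1}\sqrt{a_0}\le2C_1\,2^{-j}\sqrt{a_0}\,\sqrt{E_j}.
\]
Thus $t_{j+1}-t_j\le4C_1\sqrt{E_j}$. By \eqref{eq_energy}, we have
$\sum_jE_j\le C(\gamma+1)$. The Cauchy--Schwarz inequality now gives, for every
$J\ge0$,
\begin{equation}\label{eq_tJ}
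t_J\le C(\gamma+1)+C\sqrt{J(\gamma+1)}.
\end{equation}

\smallskip
\textsc{Step 3:} \emph{Conclusion.}
Let $x_*$ be a point with $h(x_*)=e^{-L}$. Since $h$ is $1$-Lipschitz, we have
$u\ge L-\log2$ on the intrinsic ball of radius $e^{-L}$ around $x_*$. By
Lemma~\ref{lem_local}(ii), this ball has area at least $e^{-2L}$.

Let $J\ge0$ be the least integer with $4^{-J}a_0<e^{-2L}$. Then $J\le2L+C$ and
$t_J\ge L-\log2$. So \eqref{eq_tJ} yields
\[
L\le C(\gamma+1)+C\sqrt{(L+1)(\gamma+1)},
\]
and hence $L\le C(\gamma+1)$.
\end{proof}

\end{document}
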